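\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bd}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title{The prime factors of $A$--polynomials of knots\\ are characterized by $K_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $A$--polynomial of a knot records the peripheral eigenvalues of the $\SL_2(\C)$ representations of its group. Cooper, Culler, Gillet, Long and Shalen showed that the symbol $\{M,L\}$ is torsion in $K_2$ on each of its irreducible factors. We prove the converse for knots in $S^3$: apart from $M\pm1$, every irreducible polynomial with this property divides the $A$--polynomial of a hyperbolic knot. Thus every rational slope occurs in a binomial factor. We also show that every nonzero algebraic number is a root of $A_K(1,L)$ for some knot $K$.

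\medskip
\noindent{\bf AMS Classification}\quad 57K10; 57K31, 19C20

\noindent{\bf Keywords}\quad $A$--polynomial, character variety, Steinberg symbol, Dehn surgery, positive braids
\end{abstract}

\section{Introduction}

The $A$--polynomial defines a plane curve made from the eigenvalues of representations of a knot group. Which curves can be its components? Cooper, Culler, Gillet, Long and Shalen found a necessary condition in algebraic $K$--theory \cite{CCGLS}. Guilloux and March\'e proved that the condition is sufficient if one may use any 3--manifold with torus boundary \cite{GM}. That does not settle the question for knots in $S^3$, where the meridian normally generates the group. Indeed, for a knot with no closed essential surface in its exterior this excludes most candidates; see \cite{CCGLS,CL}. Here we prove that among all knots in $S^3$ it excludes only $M\pm1$. This determines the irreducible factors of $A$--polynomials of knots, though not which products of them occur as a whole $A$--polynomial. Section 2 recalls the $A$--polynomial and what we need about $K_2$. Section 3 presents our topological tool, a theorem of Johnson and Livingston \cite{JL}. The characterization is proved in Section 4 and applied in Section 5.

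\section{The $A$--polynomial}

Let $K$ be an oriented knot in $S^3$, with exterior $E$, meridian $\mu$ and preferred longitude $\lambda$. Call $(m,l)\in(\C^*)^2$ an {\it eigenvalue pair} of $K$ if for some representation $\rho\colon\pi_1E\to\SL_2(\C)$ the matrices $\rho(\mu)$ and $\rho(\lambda)$ have a common eigenvector, with eigenvalues $m$ and $l$. The eigenvalue pairs form a constructible set of dimension one, invariant under field automorphisms of $\C$. The {\it $A$--polynomial} $A_K\in\Z[M,L]$ is the primitive square-free polynomial that defines the one-dimensional part of its closure \cite{CCGLS}. We keep the factor $L-1$, and we disregard signs and monomial factors.

Throughout, an {\it irreducible polynomial} is a nonconstant irreducible $P\in\Z[M,L]$ other than $\pm M$ and $\pm L$. Let $F_P$ be the fraction field of $\Z[M,L]/(P)$. A {\it generic point} of $P$ is a complex zero with a transcendental coordinate, that is, an embedding of $F_P$ in $\C$. The automorphisms of $\C$ permute the generic points transitively, and these points are Zariski dense in the curve $P=0$. A constructible set that is dense in a curve omits only finitely many of its points. So $P$ divides $A_K$ if and only if one, and then every, generic point of $P$ is an eigenvalue pair of $K$.

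For a field $F$, the group $K_2(F)$ is generated by symbols $\{a,b\}$, with $a,b\in F^*$. They are bimultiplicative and satisfy $\{a,1-a\}=0$; it follows that they are skew-symmetric. We say that $P$ is a {\it torsion polynomial} if $\{M,L\}$ has finite order in $K_2(F_P)$. For example, $1-M-L$ is one.

Write $d(u)$ for the diagonal matrix with entries $u$ and $u^{-1}$. Commuting elements $x,y$ of a group $G$ define a map from the torus to $BG$, and hence a class $x\star y\in H_2(G;\Z)$. We use the following standard facts.

\begin{enumerate}
\item If $F$ is algebraically closed, then $K_2(F)$ is torsion-free \cite{BT}.
\item For any field extension $F\subset F'$, the kernel of $K_2(F)\to K_2(F')$ is torsion. (Use the transfer for finite extensions and Milnor's exact sequence \cite{Mi1} for $F\subset F(t)$.)
\item If $F$ is algebraically closed of characteristic zero, then $H_2(\SL_2(F);\Z)\cong K_2(F)$ \cite{Ma,DS}. Up to sign, the class $d(a)\star d(b)$ corresponds to $2\{a,b\}$ \cite[Lemma 8.3]{Mi2}.
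\item $K_2(\Qb)=0$. This follows from (1), because $K_2$ of a number field is torsion \cite{Ga}.
\end{enumerate}

The necessary condition of \cite{CCGLS} can now be seen. Let $P$ divide $A_K$, and let $\rho$ realize a generic point $(m,l)$. If $m=\pm1$, then either $\rho(\mu)$ is parabolic or the whole image of $\rho$ is central. In both cases $l=\pm1$, which is absurd. So $P\neq M\pm1$, and we may take $\rho(\mu)=d(m)$ and $\rho(\lambda)=d(l)$. The peripheral torus bounds $E$, so $d(m)\star d(l)=0$ in $H_2(\SL_2(\C);\Z)$. By (2) and (3), $P$ is a torsion polynomial.

\section{The Theorem of Johnson and Livingston}

A group is a quotient of a knot group exactly when it is finitely generated and is the normal closure of one element \cite{GA}. Following Edmonds and Livingston \cite{EL}, Johnson and Livingston determined the possible images of the longitude \cite{JL}. We need only the case of perfect groups.

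\begin{thm}[Johnson and Livingston]\label{thm_JL}
Let $G$ be a finitely generated perfect group that is the normal closure of an element $x$. Let $y$ commute with $x$, and suppose $x\star y=0$ in $H_2(G;\Z)$. Then there are a knot in $S^3$ and a surjection $\rho$ from its group to $G$ with $\rho(\mu)=x$ and $\rho(\lambda)=y$.
\end{thm}

We include a proof, since its surgeries will be used again. Let $K$ be a knot in a closed oriented 3--manifold $Y$, and let $\rho\colon\pi_1(Y-K)\to G$ be a surjection taking the meridian to $x$. Call a closed curve in $Y-K$ {\it silent} if $\rho$ kills it. If all components of a link $B$ are silent, then $\rho$ is trivial on each boundary torus of a tubular neighborhood of $B$. So $\rho$ survives any surgery on $B$. It remains surjective, and it is unchanged near $K$.

A {\it finger move} replaces a component $b$ of a link in $Y-K$ by its band sum with a small meridian of $K$. The new link is isotopic to the old one in $Y$. Since $\rho$ is onto, we can choose the band so as to multiply $\rho(b)$ by any given conjugate of $x^{\pm1}$.

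\begin{proof}[Proof of Theorem \ref{thm_JL}]
In dimension two, oriented bordism agrees with homology. So the map $T^2\to BG$ given by $x$ and $y$ extends over a compact oriented 3--manifold $N$ with $\bd N=T^2$. After taking connected sums with copies of $S^1\times S^2$, we may assume that $N$ is connected and that $\pi_1N\to G$ is onto. Attach a solid torus whose meridian is the first circle of $T^2$. We get a knot $K$ in a closed manifold $Y$, with a meridian mapping to $x$ and a parallel curve $\ell$ mapping to $y$.

By the Lickorish--Wallace theorem, surgery on some framed link $B\subset Y-K$ turns $Y$ into $S^3$. The conjugates of $x$ generate $G$, so finger moves make every component of $B$ silent. They do not change the result of the surgery. Hence we may assume $Y=S^3$.

It remains to make the linking number of $\ell$ and $K$ zero. The element $x^{-1}$ is a product of commutators, and each entry of these commutators is a product of conjugates of $x^{\pm1}$. Therefore some product of conjugates of $x^{\pm1}$ with exponent sum one is trivial in $G$. Perform the corresponding finger moves on a small round circle. This gives a silent unknot that links $K$ once. Surgery on it with coefficient $\pm1$ returns $S^3$ and changes the linking number of $\ell$ and $K$ by $\mp1$. Repeat until $\ell=\lambda$.
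\end{proof}

The first paragraph of this proof is the bordism argument that also underlies the criterion of Guilloux and March\'e \cite{GM}; I believe its use for $A$--polynomials goes back to Ghys. We will also use a result of Silver and Whitten \cite{SW}: the group of any knot is the image of the group of a hyperbolic knot, under a map taking meridian to meridian and longitude to longitude.

\section{The Theorem}

\begin{thm}\label{thm_main}
For an irreducible polynomial $P$ the following are equivalent.
\begin{enumerate}
\item[\rm(a)] $P$ is a torsion polynomial other than $M\pm1$.
\item[\rm(b)] $P$ divides the $A$--polynomial of a knot in $S^3$.
\item[\rm(c)] $P$ divides the $A$--polynomial of a hyperbolic knot in $S^3$.
\item[\rm(d)] For some knot in $S^3$, the $\SL_2(\C)$ character variety has a one-dimensional component that contains irreducible characters and whose eigenvalue pairs are dense in a complex component of the curve $P=0$.
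\end{enumerate}
Furthermore, let $m,l\in\Qb^{\,*}$ with $m\neq\pm1$. Then there are two knots whose $A$--polynomials define curves having smooth branches through $(m,l)$ with different tangent lines.
\end{thm}

\begin{proof}
We saw in Section 2 that (b) implies (a). The result of Silver and Whitten shows that (b) and (c) are equivalent, and (d) clearly implies (b). We prove that (a) implies (d), and the last assertion, together.

Let $(m,l)$ be either a generic point of a polynomial $P$ as in (a), or an algebraic point with $m\neq\pm1$. Let $\Omega$ be the algebraic closure of $\Q(m,l)$ in $\C$. In both cases $m\ne\pm1$, and $\{m,l\}=0$ in $K_2(\Omega)$ by facts (1) and (4). By fact (3), $d(m)\star d(l)=0$ in $H_2(\SL_2(\Omega);\Z)$. The group $\SL_2(\Omega)$ is not finitely generated, so we first exhaust it by subgroups to which Theorem \ref{thm_JL} applies.

Put
\[
e_+(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
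e_-(r)=\begin{pmatrix}1&0\\r&1\end{pmatrix},\qquad
w(u)=\begin{pmatrix}0&u\\-u^{-1}&0\end{pmatrix}.
\]
Then
\begin{equation}\label{eq_w}
w(u)=e_+(u)\,e_-(-u^{-1})\,e_+(u),\qquad d(u)=w(u)\,w(1)^{-1}.
\end{equation}
Let $U$ be a finitely generated subgroup of $\Omega^*$ containing $-1$, $2$, $m$, $l$ and $m^2-1$. Its additive span is a ring $R$. Let $G_U$ be the group generated by all $e_\pm(r)$ with $r\in R$. By \eqref{eq_w} it contains $w(u)$ and $d(u)$ for all $u\in U$.

\begin{lem}\label{lem_group}
The group $G_U$ is finitely generated and perfect, and it is the normal closure of $d(m)$.
\end{lem}

\begin{proof}
The $e_\pm(u)$ with $u\in U$ generate $G_U$. Conjugation by $d(s)$ takes $e_\pm(r)$ to $e_\pm(s^{\pm2}r)$. So $G_U$ is generated by the finitely generated group $d(U)$ together with the $e_\pm(v)$, where $v$ runs over representatives of the finite group $U/U^2$. Next,
\[
[\,d(m),e_\pm(r)\,]=e_\pm\big((m^{\pm2}-1)\,r\big),
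\]
and $m^{\pm2}-1$ is a unit of $R$. Hence every generator $e_\pm(r)$ is a commutator with $d(m)$.
\end{proof}

As $U$ grows, the $G_U$ form a directed family with union $\SL_2(\Omega)$. Homology commutes with direct limits, so we can fix $U$ such that $d(m)\star d(l)=0$ in $H_2(G_U;\Z)$. Write $G=G_U$.

By a {\it model} we mean a knot in $S^3$ with a surjection $\rho\colon\pi_1E\to G$ such that $\rho(\mu)=d(m)$ and $\rho(\lambda)=d(l)$. Models exist by Lemma \ref{lem_group} and Theorem \ref{thm_JL}. For a generic point this already proves (b). To get more we must control the deformations of $\rho$.

Let $\g=\mathfrak{sl}_2(\C)$, with the adjoint action and the trace form $\langle\ ,\ \rangle$. Since $G$ contains $\SL_2(\Z)$, it acts irreducibly on both $\C^2$ and $\g$. The next lemma is an infinitesimal form of the familiar principle, due to Borel and Tits, that abstract homomorphisms of such groups come from homomorphisms of rings.

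\begin{lem}\label{lem_rigid}
A class in $H^1(G;\g)$ that restricts to zero on the subgroup generated by $d(m)$ and $d(l)$ is zero. If $m$ and $l$ are algebraic, then $H^1(G;\g)=0$.
\end{lem}

\begin{proof}
Let $\e^2=0$. A cocycle $z$ gives a homomorphism $\sigma(g)=(1+\e z(g))g$ from $G$ to $\SL_2(\C[\e])$. Changing $z$ by a coboundary conjugates $\sigma$ by a matrix congruent to $1$ modulo $\e$. Since $m^2\ne1$, we may assume that $\sigma(d(m))$ is diagonal. Its centralizer is then diagonal, so $\sigma(d(u))=d(\chi(u))$ for a homomorphism $\chi\colon U\to\C[\e]^*$ with $\chi(u)\equiv u$.

Let $x=\sigma(e_+(r))$. Conjugation by $d(\chi(2))$ takes $x$ to $x^4$. If $x$ has trace $2+\e a$, then $x^4$ has trace $2+16\e a$. So $a=0$, and $n=x-1$ has square zero. Thus conjugation by $d(\chi(2))$ multiplies $n$ by $4$, which forces $n$ to be strictly upper triangular. The same reasoning applies to $e_-$. Hence
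\[
\sigma(e_\pm(r))=e_\pm(f_\pm(r))
\]
for additive maps $f_\pm\colon R\to\C[\e]$ with $f_\pm(r)\equiv r$. After a further diagonal conjugation, $f_+(1)=1$.

For $u\in U$ the matrix $\sigma(w(u))$ conjugates $d(\chi(m))$ to its inverse, so its diagonal entries vanish. The diagonal entries of $e_+(a)e_-(b)e_+(a)$ equal $1+ab$. So \eqref{eq_w} gives
\[
f_-(-u^{-1})=-f_+(u)^{-1},\qquad \sigma(w(u))=w(f_+(u)),\qquad \chi(u)=f_+(u).
\]
Thus $f_+$ is multiplicative on $U$, which spans $R$. It is therefore a ring homomorphism, and $f_-=f_+$. Write $f_+(r)=r+\e D(r)$, where $D\colon R\to\C$ is a derivation.

If the class of $z$ vanishes on the subgroup generated by $d(m)$ and $d(l)$, then $\sigma$ does not change the eigenvalues of these matrices, so $D(m)=D(l)=0$. The same is true when $m$ and $l$ are algebraic. Since $R$ is algebraic over $\Q(m,l)$, in either case $D=0$. Hence $\sigma$ is the inclusion.
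\end{proof}

Call a model {\it minimal} if $\dim H^1(E;\g)$ is as small as possible, where $\pi_1E$ acts through $\rho$. All models have the same peripheral representation, so we may identify their groups $H^1(\bd E;\g)$. Cup product and the trace form give a skew form $\omega$ on this space. Because $m^2\neq1$, the two root spaces of $\g$ contribute no cohomology on the torus. So $H^1(\bd E;\g)\cong\C^2$, the coordinates of a class being the diagonal parts of its values on $\mu$ and $\lambda$.

\begin{lem}\label{lem_surgery}
Let $E$ be the exterior of a minimal model, and let $z_0\in H^1(E;\g)$ be a class that is not pulled back from $H^1(G;\g)$. Then there are a minimal model with exterior $E'$ and a class $z'\in H^1(E';\g)$ such that $\omega(z'|_{\bd E'},z_0|_{\bd E})\neq0$.
\end{lem}

\begin{proof}
By the inflation-restriction sequence, $z_0$ restricts to a nonzero equivariant homomorphism $\ker\rho\to\g$. Let $N$ be the group of elements of $\ker\rho$ that have linking number zero with the knot. For $c\in\ker\rho$ and $\gamma\in\pi_1E$, the commutator $[\gamma,c]$ lies in $N$, and
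\[
z_0([\gamma,c])=(\Ad\rho(\gamma)-1)\,z_0(c).
\]
So $z_0(N)$ is a nonzero $G$--invariant additive subgroup of $\g$. It therefore spans $\g$. By polarization, some $c\in N$ has $\langle z_0(c),z_0(c)\rangle\neq0$.

Represent $c$ by a simple closed curve in $E$. Crossing changes of this curve with itself do not alter its homotopy class in $E$, so we may take it to be unknotted in $S^3$. Let $E_n$ be the result of $1/n$ surgery on $c$, so that $E_0=E$. Since $c$ is a silent unknot with linking number zero, each $E_n$ is the exterior of a model.

Let $E^\circ$ be the exterior of $c$ in $E$, and put $V=H^1(E^\circ;\g)$. The action on $\g$ is trivial along the new boundary torus. So evaluation on the meridian and on the preferred longitude of $c$ defines linear maps $A,B\colon V\to\g$, and
\[
H^1(E_n;\g)=\ker(A+nB).
\]
In particular $Az_0=0$ and $Bz_0=z_0(c)$. The cup product of two classes in $V$ evaluates to zero on $\bd E^\circ$. With a suitable choice of the sign of $\omega$, and with restriction to $\bd E$ understood, this says
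\begin{equation}\label{eq_cup}
\omega(z,z')=\langle Az,Bz'\rangle-\langle Bz,Az'\rangle\qquad(z,z'\in V).
\end{equation}

By minimality, the rank of $A+nB$ is at most the rank of $A$ for every integer $n$. Hence the rank of $A$ is the generic rank of the pencil $A+tB$, $t\in\C$. The kernels of the pencil thus form an algebraic vector bundle on a Zariski open set containing $t=0$. So $z_0$ extends to a polynomial family $z_t\in V$ with $(A+tB)z_t=0$. By \eqref{eq_cup},
\[
\omega(z_t,z_0)=\langle Az_t,Bz_0\rangle=-t\,\langle Bz_t,Bz_0\rangle .
\]
This polynomial is not identically zero, since $\langle Bz_0,Bz_0\rangle\ne0$. Choose an integer $n$ at which it does not vanish and at which the pencil has its generic rank. Take $E'=E_n$ and $z'=z_n$.
\end{proof}

\begin{lem}\label{lem_curve}
For a minimal model, the character of $\rho$ is a smooth point of a one-dimensional component of the character variety. Near this point the eigenvalue pair gives an immersion into $(\C^*)^2$. In the coordinates $(\log M,\log L)$ its tangent line is the image of $H^1(E;\g)$ in $H^1(\bd E;\g)$.
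\end{lem}

\begin{proof}
Consider a nonzero class in $H^1(E;\g)$. If it is pulled back from $G$, its restriction to $\bd E$ is nonzero by Lemma \ref{lem_rigid}. If not, its restriction is nonzero by Lemma \ref{lem_surgery}. So restriction is injective. By Poincar\'e duality its image has half the dimension of $H^1(\bd E;\g)$. Hence $\dim H^1(E;\g)=1$.

The Zariski tangent space at an irreducible character embeds in $H^1(E;\g)$ \cite{W}. On the other hand, $\rho$ is irreducible and is not central on the peripheral torus, so by Thurston's bound every component through its character has dimension at least one \cite[Proposition 3.2.1]{CS}. This proves the first assertion. Since $m\neq\pm1$, the eigenvalues $M$ and $L$ are holomorphic functions near this character. The restriction of a tangent vector to $\bd E$ has coordinates $(d\log M,d\log L)$, and the rest follows.
\end{proof}

Suppose $(m,l)$ is a generic point of $P$. By Lemma \ref{lem_curve}, the eigenvalue pairs of a one-dimensional component of the character variety are dense in a component of $A_K=0$ through $(m,l)$. Distinct irreducible curves defined over $\Qb$ meet only at algebraic points. So this is a component of $P=0$, and (d) holds.

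Suppose instead that $m$ and $l$ are algebraic. By Lemma \ref{lem_rigid}, a generator $z_0$ of $H^1(E;\g)$ for a minimal model is not pulled back from $G$. Lemma \ref{lem_surgery} then gives a second minimal model whose line in $H^1(\bd E;\g)$ is different. By Lemma \ref{lem_curve} these two models supply the required branches.
\end{proof}

\section{Consequences}

A representation of the group of $K$ extends to the group of $K\#K'$ with abelian image on the second summand, and with the same eigenvalue pair. So the $A$--polynomial of each summand divides that of the sum. It follows that any finite set of polynomials satisfying (a) occurs among the factors for a single hyperbolic knot.

On curves of genus zero, condition (a) can be read from the Newton polygon. The coefficients along an edge of the polygon form a polynomial in one variable. One says that $P$ is {\it tempered} if all the roots of these edge polynomials are roots of unity. This holds exactly when all tame symbols of $\{M,L\}$ are roots of unity; see \cite{CCGLS,RV}.

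\begin{cor}\label{cor_rational}
Let $P\neq M\pm1$ be an irreducible polynomial whose complex components are rational curves. Then $P$ divides the $A$--polynomial of a hyperbolic knot in $S^3$ if and only if $P$ is tempered.
\end{cor}

\begin{proof}
The field $F_P$ embeds in $\Qb(t)$ as the function field of a component. By Milnor's exact sequence \cite{Mi1} and fact (4), the tame symbols embed $K_2(\Qb(t))$ in a direct sum of copies of $\Qb^{\,*}$. So $\{M,L\}$ is torsion there if and only if $P$ is tempered. Now apply fact (2) and Theorem \ref{thm_main}.
\end{proof}

For example, $1-M-L$ is a factor. So is $M^pL^q-1$ for all coprime $p$ and $q$ with $q\neq0$. So is every cyclotomic polynomial in $M$ alone, except $M\pm1$.

If the exterior of $K$ has no closed essential surface, then $A_K(\pm1,L)$ has no roots other than $0$ and $\pm1$; see \cite{CCGLS,CL}. In particular the slope $p/q$ of a factor $M^pL^q-1$ must then be an integer. Any other root $\alpha$ of $A_K(1,L)$ gives a {\it hole}: a point $(1,\alpha)$ of the curve that is not an eigenvalue pair. The polynomial $A_K(1,L)$ is never identically zero, since $M-1$ is never a factor. So its roots are algebraic, and we now see that nothing more can be said about them.

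\begin{cor}\label{cor_holes}
Every nonzero algebraic number is a root of $A_K(1,L)$ for some hyperbolic knot $K$ in $S^3$.
\end{cor}

\begin{proof}
For $\alpha=\pm1$ use the factor $L\mp1$. Otherwise apply the last part of Theorem \ref{thm_main} to the point $(\alpha,1)$. At least one of the two branches does not lie in the line $L=1$. So there is a torsion polynomial $P\neq L\pm1$ with $P(\alpha,1)=0$. By skew-symmetry, $P(L,M)$ is also a torsion polynomial. It is not $M\pm1$, and it vanishes at $(1,\alpha)$. Apply Theorem \ref{thm_main} again.
\end{proof}

Up to a change of longitude, all of these factors occur already for closures of positive braids. The substitution below does not affect the roots at $M=1$. Hence Corollary \ref{cor_holes} also holds with positive braid knots in place of hyperbolic knots.

\begin{cor}\label{cor_braid}
Let $P\neq M\pm1$ be a torsion polynomial. For infinitely many positive integers $N$, the polynomial $P(M,M^NL)$ divides the $A$--polynomial of a positive braid knot.
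\end{cor}

\begin{proof}
Take a model $(K,\rho)$ for a generic point $(m,l)$ of $P$. We will braid $K$ about a silent axis.

The element $w(1)\in G$ conjugates $d(m)$ to its inverse, and $\rho$ is onto. So there is an arc $\tau$ joining two points of $K$ such that the meridians at its ends, compared along $\tau$, have inverse images. Isotope $K\cup\tau$ so that $\tau$ is a short segment between two parallel, equally oriented segments of $K$. Choose an axis around which these two segments run forward, with $\tau$ in a fiber disk. Alexander's procedure braids the rest of $K$ without disturbing them.

Thus $K$ is the closure of a braid $\beta$, and $\rho$ is given by a sequence $(x_1,\dots,x_n)$ of conjugates of $d(m)$. The sequence generates $G$, is fixed by $\beta$, and contains an adjacent pair $(y,y^{-1})$. The axis maps to the product $x_1\cdots x_n$. Two operations on $\beta$ preserve $K$ and $\rho$. Conjugation performs the moves $(a,b)\mapsto(aba^{-1},a)$ and their inverses, which keep the product fixed. Markov stabilization repeats the last entry.

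Moves of the first kind can turn $(z,y,y^{-1})$ into either of
\[
(y,\;y^{-1},\;z)\qquad\text{and}\qquad(zyz^{-1},\;zy^{-1}z^{-1},\;z).
\]
So the pair can be put anywhere, and conjugated by any other entry or its inverse, while the other entries stay as they are. Move the pair to the end and stabilize once. Now the entries outside the pair generate $G$. From here on we can make the last entry any conjugate of $d(m)$ and stabilize. This multiplies the product by that conjugate and leaves the pair available. The conjugates of $d(m)$ generate $G$ and are closed under inversion, so we can make the product trivial.

Let the resulting braid $\beta$ have $n$ strands. Its axis is silent, so $\rho$ survives the surgery that inserts $k$ positive full twists. For large $k$ the braid $\beta\Delta^{2k}$ is positive. The old longitude has linking number $kn^2$ with the new knot, which therefore has the eigenvalue pair $(m,\,lm^{-kn^2})$. This is a generic point of $P(M,M^{kn^2}L)$.
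\end{proof}

\end{document}
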